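\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Bad}{\mathrm{Bad}(\mathbf{w},\mathbf{s})}
\newcommand{\sep}{\,:\,}

\title{Schmidt's game on homogeneous spaces: bounded orbits and weighted badly approximable matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

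\begin{document}
\maketitle

\begin{abstract}
We prove that the points with bounded orbit under a diagonalisable flow on a finite volume homogeneous space form a hyperplane absolute winning set, as conjectured by An, Guan and Kleinbock. We also prove Kleinbock's conjecture that the weighted badly approximable $m\times n$ matrices form a winning set, for all $m$, $n$ and all weights. Our approach is to regard a position of the game as a family of functions with the supremum norm, and to have Alice force a power law between pairs of scales. It applies to arbitrary lacunary sequences of group elements.

\emph{Mathematics Subject Classification} 2020: primary: 37A17, 11J13; secondary: 11J83, 22E40, 91A44.

\emph{Key words and phrases}: Schmidt's game, bounded orbits, badly approximable matrices.
\end{abstract}

\section{Hyperplane games and winning sets}

In Schmidt's $(\alpha,\beta)$-game \cite{Sch66}, Bob and Alice take turns choosing closed balls in a complete metric space, starting with Bob. Each of Alice's radii is $\alpha$ times the preceding radius, and each of Bob's is $\beta$ times the preceding radius. A ball of radius $r'$ may follow a ball of radius $r$ if their centres are at most $r-r'$ apart. The point common to all the balls is the \emph{outcome}. A set is \emph{$\alpha$-winning} if, for every $\beta\in(0,1)$, Alice can steer the outcome into it. It is \emph{winning} if this holds for some $\alpha\in(0,1)$.

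We mostly use two variants of this game in $\R^k$. In both, Bob chooses closed balls $B_0\supseteq B_1\supseteq\cdots$ whose radii satisfy $\rho_{i+1}\geq\beta\rho_i$, and Alice answers each ball by deleting slabs. A \emph{slab of width $\delta$} is the $\delta$-neighbourhood of an affine hyperplane.
\begin{enumerate}
\item In the \emph{hyperplane absolute game} \cite{BFKRW}, which builds on \cite{McM}, we have $0<\beta<1/3$. Alice deletes one slab of width at most $\beta\rho_i$, and $B_{i+1}$ must avoid it. A set $S$ is \emph{hyperplane absolute winning} (HAW) if for every $\beta$ she can ensure that $\bigcap_iB_i$ meets $S$.
\item In the \emph{hyperplane potential game} \cite{FSU}, we have $0<\beta<1$ and a second parameter $\gamma>0$. Alice deletes countably many slabs, whose widths $\delta_1,\delta_2,\dots$ satisfy $\sum_l\delta_l^\gamma\leq(\beta\rho_i)^\gamma$. Bob need not avoid them. Alice wins if the radii do not tend to zero, or if the outcome lies in a deleted slab or in $S$.
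\end{enumerate}
We say that $S$ is HAW \emph{in} an open set $U$ if $S\cup(\R^k\setminus U)$ is HAW. A subset of a manifold is HAW if it is HAW in every chart. We need the following known facts. For the first three see \cite{BFKRW,KW15}. The fourth is immediate from the rules, and the fifth is \cite[Theorem C.8]{FSU}.

\begin{thm}\label{props}
\hspace{1mm}
\begin{enumerate}
\item HAW subsets of $\R^k$ are $\alpha$-winning for all $\alpha<1/2$, and have Hausdorff dimension $k$ in every nonempty open set.
\item A countable intersection of HAW sets is HAW.
\item The HAW property is preserved by $C^1$ diffeomorphisms, and on a manifold it can be checked in any one atlas.
\item If $S\subseteq\R^k$ is HAW, then so is $S\times\R^{k'}$.
\item A set is HAW if and only if Alice can win the hyperplane potential game for all $\beta$ and $\gamma$.
\end{enumerate}
\end{thm}

Farkas, Fraser, Nesharim and Simmons \cite{FFNS} moved Schmidt's game from points to compact sets, and to functions with the supremum norm. There Alice can force a power law between every pair of scales, namely positive lower dimension. In one of their strategies she does so in blocks of turns of growing length, each aimed at a much finer scale. Our strategy for the game on points has a similar form. We replace Bob's ball by the functions on it which record the lengths of lattice vectors at a future time $t$. Alice's aim is to keep their supremum norms above a fixed power of $\rho/r$, where $\rho$ is the current radius and $r$ is the radius at which time $t$ is resolved. This is more than boundedness of the orbit requires, and the surplus is what allows an induction on $\rho/r$.

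\section{Results}

\subsection{Bounded orbits}

Let $G$ be a Lie group and $\Gamma$ a lattice in $G$. A subset of $G/\Gamma$ is \emph{bounded} if it is relatively compact. A one-parameter subgroup $F$ of $G$ is \emph{$\Ad$-diagonalisable} if $\Ad g$ is diagonalisable over $\C$ for every $g\in F$.

\begin{thm}\label{flows}
For every Lie group $G$, lattice $\Gamma$ and $\Ad$-diagonalisable one-parameter subgroup $F$, the set $\{x\in G/\Gamma\sep Fx\textup{ is bounded}\}$ is HAW.
\end{thm}

This is the conjecture of An, Guan and Kleinbock \cite[Conjecture 7.1]{AGK}, who proved it for $\SL_3(\R)/\SL_3(\Z)$. The other earlier results known to us concern rank one \cite{Dani,McM}, the flows on $\SL_d(\R)/\SL_d(\Z)$ associated with equal weights \cite{BFS}, a further class of flows on that space \cite{GW}, and quotients of products of copies of $\SL_2(\R)$ \cite{AGGL}. In general, the size of the set was known from the following solution of a conjecture of Margulis \cite{KM96}.

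\begin{thm}[Kleinbock--Margulis, 1996]\label{km}
Let $G$ be connected and semisimple without compact factors, and let $\Gamma$ be irreducible. If $F$ is a one-parameter subgroup and $\Ad F$ has an eigenvalue off the unit circle, then the points with bounded $F$-orbit have full Hausdorff dimension in every nonempty open set.
\end{thm}

Full dimension says nothing about intersections, and the modified games of \cite{KW10} depend on the flow. Theorems \ref{props} and \ref{flows} allow any countable family of flows to be treated at once.

\begin{cor}
Given countably many $\Ad$-diagonalisable one-parameter subgroups of $G$, the points of $G/\Gamma$ which have a bounded orbit under each of them form a set of full Hausdorff dimension.
\end{cor}

Our proof uses only the growth of the flow. Call a countable family of numbers $R_t\geq1$ \emph{lacunary} if $\#\{t\sep R\leq R_t\leq2R\}$ is bounded independently of $R$.

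\begin{thm}\label{lacunary}
Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors, and let $\Gamma$ be an irreducible lattice. If $(g_t)$ is a sequence in $G$ and the norms $\|\Ad g_t\|$ are lacunary, then the set of $x\in G/\Gamma$ for which $\{g_tx\}_t$ is bounded is HAW.
\end{thm}

This covers the flows of Theorem \ref{km}, diagonalisable or not. For matrices acting on tori there is an analogous theorem in \cite{BFK}.

\begin{rem}
It would not be enough to assume that $\|\Ad g_t\|\to\infty$. The only bounded horocycle orbits in $\SL_2(\R)/\SL_2(\Z)$ are the periodic ones, and their union has dimension $2$.
\end{rem}

\subsection{Weighted badly approximable matrices}

Let $\mathbf{w}=(w_1,\dots,w_m)$ and $\mathbf{s}=(s_1,\dots,s_n)$ have positive entries, with $\sum w_i=\sum s_j=1$. Write $\Bad$ for the set of real $m\times n$ matrices $\Theta$ such that
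\[
\inf_{p\in\Z^m,\ q\in\Z^n\setminus\{0\}}\ \max_i|(\Theta q-p)_i|^{1/w_i}\cdot\max_j|q_j|^{1/s_j}>0 .
\]

\begin{thm}\label{matrices}
For all $m,n\geq1$ and all weights, $\Bad$ is HAW. In particular, it is winning, and any countable intersection of such sets in $\R^{mn}$ has Hausdorff dimension $mn$.
\end{thm}

The winning property goes back to a question of Kleinbock \cite{K98}, now known as Kleinbock's conjecture. For equal weights it is due to Schmidt \cite{Sch69}, and the HAW property to Broderick, Fishman and Simmons \cite{BFS}. For vectors, intersections were treated in \cite{BPV,Ber}, and the winning and HAW properties in the plane in \cite{An,NS}. The strongest earlier result known to us for general weights is the following \cite{BNY}.

\begin{thm}[Beresnevich--Nesharim--Yang, 2021]
If $n=1$, then $\Bad$ is HAW for all $m$ and all weights.
\end{thm}

\subsection{Compact sets of badly approximable matrices}

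Let $\KK(\R^k)$ be the space of nonempty compact subsets of $\R^k$ with the Hausdorff metric $d_H$. We write $\dim_L$ for the lower dimension, as defined in \cite{FFNS}.

\begin{thm}\label{compact}
Let $S\subseteq\R^{mn}$ be the intersection of countably many sets $\Bad$. Then $\{E\in\KK(\R^{mn})\sep E\subseteq S\}$ is winning. For every $\varepsilon>0$ it contains a set $E$ with $\dim_LE\geq mn-\varepsilon$.
\end{thm}

\begin{rem}
Baire category gives the opposite answer. Each $\Bad$ is a countable union of closed nowhere dense sets, so the compact sets disjoint from it are residual.
\end{rem}

\section{Proofs}

We use several existing ideas. The descent through derivatives in Lemma \ref{guard} goes back to Schmidt \cite{Sch69}. Lemma \ref{campaign} is a game version of the flag argument of Kleinbock and Margulis \cite{KM98}. The use of a second, auxiliary diagonal action comes from \cite{BNY}. Diophantine conditions on a unipotent direction, like the one behind Lemma \ref{fixed}, appear in \cite{LMMS}.

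\subsection{Heights and the main proposition}\label{setup}

Until the end of Section \ref{pflac}, $G$ is a connected semisimple Lie group with trivial centre and no compact factors. We identify it with its adjoint image in $\SL(\fg)$. Put $N=\dim\fg$ and $V=\bigwedge\fg$. The group $\SL(\fg)$ acts on $V$, the algebra $\fg$ acts on $V$ by derivations, and an inner product on $\fg$ induces a norm $|\cdot|$ on $V$. The lattice $\Gamma$ will be of one of two kinds. For each kind we define a set $\Omega\subseteq V$, a group $H\supseteq G$ and a class of \emph{admissible} unit vectors in $\fg$.

\medskip
\noindent\textbf{Case (A).} \emph{The algebra $\fg$ has a rational form which is simple over $\Q$, and $\Gamma$ is commensurable with the stabiliser in $G$ of a lattice $\Lambda$ in this form.}

Replace $\Lambda$ by a multiple so that $[\Lambda,\Lambda]\subseteq\Lambda$, and choose the inner product so that $\Lambda$ has covolume one. For each primitive subgroup $W\subseteq\Lambda$, let $v_W$ be the exterior product of a basis of $W$, with $v_{\{0\}}=1$. Set
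\[
\Omega=\{v_W\sep0<\operatorname{rank}W<N\},\qquad H=\SL(\fg).
\]
All unit vectors are admissible. No $v_W\in\Omega$ is annihilated by $\fg$, since $W$ would then span a proper rational ideal. We recall the standard inequality
\begin{equation}\label{submod}
|gv_{W\cap W'}|\,|gv_{W\vee W'}|\leq|gv_W|\,|gv_{W'}|\qquad(g\in H),
\end{equation}
where $W\vee W'$ is the smallest primitive subgroup containing $W$ and $W'$.

\medskip
\noindent\textbf{Case (B).} \emph{The group $G$ has real rank one and $\Gamma$ is non-uniform.}

Use the inner product given by a Cartan involution, and let $K$ be the corresponding maximal compact subgroup. Let $h$ span a Cartan subspace, and let $\fn$ be the sum of the eigenspaces of $\ad h$ with positive eigenvalue. Let $v_\fn$ be a unit vector in $\bigwedge^{\dim\fn}\fn$. If $v$ is a nonzero multiple of a vector in $Gv_\fn$, then $g\mapsto\log|gv|$ is a fixed positive multiple of a Busemann function on $K\backslash G$. Every horoball has the form $\{g\sep|gv|<1\}$ for such a $v$.

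By \cite{GR}, there is a $\Gamma$-invariant family of disjoint open horoballs whose complement is compact modulo $\Gamma$. Let $\Omega$ contain one vector $v$ for each of them, and set $H=G$. A point at depth $s$ in one of these horoballs is at distance at least $s$ from the others. Hence
\begin{equation}\label{horo}
|gv|\,|gv'|\geq1\qquad(g\in H,\ v\neq v'\in\Omega).
\end{equation}
Fix a unit eigenvector $X_0$ of $\ad h$ with the largest eigenvalue. The admissible vectors are those in $KX_0$.

\medskip
In both cases define
\[
\mu(g)=\inf_{v\in\Omega}|gv|>0\qquad(g\in H).
\]
For every $c>0$, the set $\{g\Gamma\sep g\in G,\ \mu(g)\geq c\}$ is bounded. In case (A) this follows from Mahler's criterion and \cite[Theorem 1.13]{Rag}. In case (B) it follows from the choice of the horoballs.

Let $\fu$ be a subalgebra of $\fg$, equal to $\fg$ in case (B), and write $e^x\in G$ for the exponential of $x\in\fu$. Let $U\subseteq\fu$ be an open ball about $0$, small enough that the following hold for some constant $C$.
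\begin{itemize}
\item[(U1)] If $x,y\in U$, then $e^xe^{-y}=e^z$ for some $z\in\fu$ with $|z|\leq C|x-y|$.
\item[(U2)] If $x\in U$ and $Z\in\fu$, then $\frac{d}{ds}\big|_{s=0}e^{x+s\zeta}=(\ad Z)e^x$ for some $\zeta\in\fu$ with $|\zeta|\leq C|Z|$.
\end{itemize}
Fix $g_*\in G$ and put $\psi(x)=e^xg_*$.

\begin{prop}\label{main}
Let $(g_t)$ be a sequence in $G$ such that the norms $R_t=\|g_t|_\fu\|$ are lacunary. Suppose that for every ball $B\subseteq U$ there are $c>0$ and $\sigma\in(0,1]$ with
\begin{equation}\label{expand}
\sup_{x\in B}|g_t\psi(x)v|\geq cR_t^\sigma\qquad\text{for all $t$ and all $v\in\Omega$}.
\end{equation}
Then $S=\{x\in U\sep\inf_t\mu(g_t\psi(x))>0\}$ is HAW in $U$.
\end{prop}

\subsection{Supremum norms on Bob's balls}

Let $\FF$ be the space of polynomials of degree at most $2N$ in the matrix entries of $e^x$. It is a finite-dimensional space of real analytic functions on $\fu$. For $b\in H$ and $v\in V$, it contains the coordinates of $b\psi(x)v$ and the function $|b\psi(x)v|^2$. Write $\|\cdot\|_B$ for the supremum norm on $B$.

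\begin{lem}\label{analytic}
There are $D\geq1$, $\rho_*\in(0,1]$ and $C>0$ such that the following hold for all $P,P'\in\FF$, all balls $B\subseteq U$ of radius $\rho\leq\rho_*$ and all $x\in B$.
\begin{enumerate}
\item[\textup{(i)}] $\displaystyle C^{-1}\max_{|\nu|\leq D+1}\rho^{|\nu|}|\partial^\nu P(x)|\leq\|P\|_B\leq C\max_{|\nu|\leq D}\rho^{|\nu|}|\partial^\nu P(x)|$.
\item[\textup{(ii)}] $\|P\|_B\|P'\|_B\leq C\|PP'\|_B$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a norm on $\FF$ and suppose that $P$ has norm one. At each point, some derivative of $P$ is nonzero. By compactness there are $D\geq1$ and $c>0$, independent of $P$, such that $\max_{|\nu|\leq D}|\partial^\nu P|\geq c$ on $\overline U$. The derivatives of order $D+1$ are uniformly bounded there.

Put $M=\max_{|\nu|\leq D}\rho^{|\nu|}|\partial^\nu P(x)|$, so that $M\geq c\rho^D$. The Taylor polynomial of $P$ at $x$ of degree $D$ has norm comparable to $M$ on $B$. The remainder, and the terms in (i) with $|\nu|=D+1$, are $O(\rho^{D+1})=O(\rho M)$. This gives (i) for small $\rho$. For polynomials of degree at most $D$, (ii) holds by rescaling and compactness. It passes to $\FF$ because the Taylor polynomials have relative error $O(\rho)$.
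\end{proof}

Fix $\beta$ and $\gamma$, and consider the potential game in $\fu$ with target $S\cup(\fu\setminus U)$. Alice waits until Bob's ball lies in $U$ and has radius at most $\rho_*$. If this never happens, she wins. Otherwise call this ball $B_0$ and its radius $\rho_0$. \emph{Stage $j$} is the first turn at which the radius is at most $\beta^j\rho_0$, and Alice deletes slabs only at these turns. From now on $B_j$ and $\rho_j$ denote the ball and radius at stage $j$, so that
\[
\beta^{j+1}\rho_0<\rho_j\leq\beta^j\rho_0,\qquad\rho_{j+1}>\beta^2\rho_j.
\]
We may assume that the radii tend to zero and that the outcome $x_\infty$ lies in no deleted slab, since otherwise Alice wins. The constants $c,C>0$ below may depend on the data of Proposition \ref{main}, on $\beta$ and on $B_0$, but on nothing else. Applying Lemma \ref{analytic}(i) to two consecutive balls gives
\begin{equation}\label{remez}
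\|P\|_{B_{j+1}}\geq c\|P\|_{B_j}\qquad(P\in\FF).
\end{equation}

Put $a_1=6\cdot2^D$. We say that Alice \emph{guards} $P\in\FF$ \emph{at level $\delta$ from stage $i$} if she does the following at every stage $j\geq i$ with $\rho_j\geq\delta^{a_1}\rho_i$. For each $\nu$ with $|\nu|<D$, she takes the affine approximation to $\partial^\nu P$ at the centre of $B_j$. If it is nonconstant, she deletes the slab of width $\delta\rho_j$ about its zero set. A guard thus uses at most $C$ slabs per stage.

\begin{lem}\label{guard}
If $\delta$ is sufficiently small and Alice guards $P$ at level $\delta$ from stage $i$, then $|P(x_\infty)|\geq\delta^{a_1}\|P\|_{B_i}$.
\end{lem}

\begin{proof}
Rescale so that $\rho_i=1$ and $\|P\|_{B_i}=1$. By Lemma \ref{analytic}(i), the derivatives of $P$ of order at most $D+1$ are bounded by $C$ on $B_i$. Moreover, some derivative of order at most $D$ has modulus at least $c\geq\delta$ at $x_\infty$.

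Suppose that $P'=\partial^\nu P$ with $|\nu|<D$, and that $|\nabla P'(x_\infty)|\geq\delta^s$, where $1\leq s\leq a_1-3$. Since $\delta\leq\beta^2$, there is a stage $j\geq i$ with $\delta^{s+3}\leq\rho_j\leq\delta^{s+2}$. The affine approximation $L$ to $P'$ at the centre of $B_j$ satisfies $|\nabla L|\geq\delta^s/2$. As $x_\infty$ avoids the deleted slab, $|L(x_\infty)|\geq\delta^{s+1}\rho_j/2$. Also $|P'-L|\leq C\rho_j^2\leq C\delta^{s+2}\rho_j$ on $B_j$. Hence
\[
|P'(x_\infty)|\geq\delta^{s+1}\rho_j/4\geq\delta^{2s+5}.
\]
Starting from $s=1$ and applying this at most $D$ times, we reach $P$ with an exponent at most $6\cdot2^D-5$.
\end{proof}

\subsection{A strategy against short vectors}

Let $f=b\psi$ with $b\in H$, and write $\|fv\|_j=\sup_{x\in B_j}|f(x)v|$. For $v\in\bigwedge^r\fg$ put
\[
\theta(v)=\theta_r=\delta^{(a_1+2)r(N-r)}.
\]
Call $v\in\Omega$ \emph{dangerous} at stage $j$ if $\|fv\|_j\leq\theta(v)$. A \emph{campaign for $f$ at level $\delta$ from stage $i$ to stage $i'$} is the following rule. At each stage $j\in[i,i']$ at which there are at most $N$ dangerous vectors $v$, Alice starts to guard each of the functions $|fv|^2$ at level $\delta$. A campaign uses at most $C(i'-i+1)$ slabs at any one stage. Put $a_2=a_1+1+(a_1+2)N^2$.

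\begin{lem}\label{campaign}
Suppose that $\delta$ is sufficiently small, independently of $b$, $i$ and $i'$, and that Alice runs such a campaign. If $\|fv\|_i\geq1$ for all $v\in\Omega$, then $\|fv\|_{i'}\geq\delta^{a_2}$ for all $v\in\Omega$.
\end{lem}

\begin{proof}
We show by induction on $j\in[i,i']$ that at most $N$ vectors are dangerous at stage $j$, and that
\begin{equation}\label{keep}
\|fv\|_j\geq\delta^{a_1+1}\theta(v)\qquad(v\in\Omega).
\end{equation}
At stage $i$ no vector is dangerous, so let $j>i$. If $v$ has not been dangerous before stage $j$, then $\|fv\|_j\geq\delta\theta(v)$ by \eqref{remez}. Otherwise let $l\in(i,j)$ be the first stage at which it was dangerous. Then $\|fv\|_l\geq\delta\theta(v)$ for the same reason, and by induction Alice guards $|fv|^2$ from stage $l$. Lemma \ref{guard} gives $|f(x_\infty)v|\geq\delta^{a_1+1}\theta(v)$. Since $x_\infty\in B_j$, this proves \eqref{keep}.

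In case (B), at most one vector is dangerous, by \eqref{horo}. In case (A), suppose that $v_W$ and $v_{W'}$ are dangerous at stage $j$, and that neither subgroup contains the other. Let their ranks be $r\leq r'$. Then $W\cap W'$ and $W\vee W'$ have ranks $r-p$ and $r'+p$ for some $p\geq1$. Since
\[
(r-p)^2+(r'+p)^2-r^2-r'^2\geq2,
\]
we have $\theta_r\theta_{r'}\leq\delta^{2a_1+4}\theta_{r-p}\theta_{r'+p}$. Inequality \eqref{keep} also holds in ranks $0$ and $N$, where $|fv|=\theta(v)=1$. By Lemma \ref{analytic}(ii) and \eqref{submod},
\[
\delta^{2a_1+2}\theta_{r-p}\theta_{r'+p}\leq\|fv_{W\cap W'}\|_j\|fv_{W\vee W'}\|_j\leq C\theta_r\theta_{r'}\leq C\delta^{2a_1+4}\theta_{r-p}\theta_{r'+p}.
\]
This is false for small $\delta$. So the dangerous subgroups form a chain, and there are fewer than $N$ of them.
\end{proof}

\subsection{Vectors which are almost fixed}

A campaign turns the lower bound $1$ into a much smaller one. The next lemma recovers the loss. It detects short vectors which are almost annihilated by $X$ using one auxiliary element of $H$.

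\begin{lem}\label{fixed}
There are an integer $A\geq1$ and a number $T_0$ with the following property. For every admissible $X$ and every $T\geq T_0$ there is $b=b(X,T)\in H$, with $\|b^{\pm1}\|\leq T^A$ on $V$, such that if $g\in G$ satisfies
\[
\mu(g)\geq T^{-1}\qquad\text{and}\qquad\mu(bg)\geq T^{-1},
\]
then every $v\in g\Omega$ satisfies $|v|\geq T$ or $|Xv|\geq T^{-A}$.
\end{lem}

\begin{proof}
\emph{Case (A).} Put $A=N^2+3N$, and let $\kappa$ be the Killing form. Let $b$ act by the scalar $T^{-(N+3)}$ on the hyperplane $\{Y\sep\kappa(Y,X)=0\}$, and by $T^{(N-1)(N+3)}$ on its Euclidean orthogonal complement. Then $b\in\SL(\fg)$ and $\|b^{\pm1}\|\leq T^A$ on $V$. Suppose that $v\in g\Omega$ has degree $r$, and that $|v|<T$ and $|Xv|<T^{-A}$.

The lattice $g\Lambda$ has covolume one, and its nonzero vectors have length at least $T^{-1}$. Take a reduced basis $Y_1,\dots,Y_N$, so that $\prod|Y_l|\leq C$. The dual basis satisfies $|Y_l^*|\leq C/|Y_l|\leq CT$. Hence the coordinate functionals $Y_I^*$ of the lattice $\bigwedge^r(g\Lambda)$ have norm at most $CT^N$.

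Since $\fg$ does not annihilate $v$, there is an $I$ for which the functional
\[
\xi(Z)=Y_I^*(Zv)\qquad(Z\in\fg)
\]
is nonzero. It takes integer values on $g\Lambda$, because $g\Lambda$ is closed under the bracket. The form $\kappa$ is also integral on $g\Lambda$, and its discriminant $\Delta\neq0$ does not depend on $g$. Therefore $\Delta\xi=\kappa(Y,\cdot)$ for some nonzero $Y\in g\Lambda$. This vector satisfies
\[
|Y|\leq CT^N|v|\leq CT^{N+1},\qquad|\kappa(Y,X)|\leq CT^N|Xv|\leq CT^{N-A}.
\]
As $\kappa$ is nondegenerate and $|X|=1$, the distance from $Y$ to the hyperplane is at most $CT^{N-A}$. Thus
\[
\mu(bg)\leq|bY|\leq CT^{-2}+CT^{(N-1)(N+3)+N-A}=CT^{-2}+CT^{-3}.
\]
For large $T$ this contradicts $\mu(bg)\geq T^{-1}$.

\emph{Case (B).} Conjugating by $K$, we may assume that $X=X_0$. The lines in the cone $\R\cdot Gv_\fn$ correspond to the boundary points of the symmetric space. The unipotent element $e^{X_0}$ fixes exactly one boundary point. Hence a vector $v$ in this cone satisfies $X_0v=0$ only if $v\in\R v_\fn$. The unit vectors of the cone form the compact analytic manifold $\pm Kv_\fn$. By \L ojasiewicz's inequality and homogeneity, there is an integer $p\geq1$ such that
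\[
\operatorname{dist}(v,\R v_\fn)\leq C|v|^{1-1/p}|X_0v|^{1/p}
\]
for all nonzero $v$ in the cone. Put $A=6p$, and choose $b\in\exp(\R h)$ with $bv_\fn=T^{-3}v_\fn$. Since $v_\fn$ has the largest weight in $V$, we have $\|b^{\pm1}\|=T^3$. If $v\in g\Omega$ satisfies $|v|<T$ and $|X_0v|<T^{-A}$, then
\[
\mu(bg)\leq|bv|\leq T^{-3}\cdot T+T^3\cdot CT^{-5}\leq CT^{-2}.
\]
This is again a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

For each $t$ choose a unit vector $Z_t\in\fu$ such that $X_t=g_tZ_t/R_t$ is an admissible unit vector. In case (A), any direction in $\fu$ which is most expanded by $g_t$ will do. In case (B), write $g_t=k\exp(sh)k'$ with $k,k'\in K$ and $s\geq0$, and take $Z_t=(k')^{-1}X_0$. Let $\sigma$ be given by \eqref{expand} for the ball $B_0$, and put
\[
Q=A+1,\qquad L_t=\frac{\sigma\log R_t}{2Q}.
\]
Let $\ell_0$ be a large integer, to be chosen in terms of $\gamma$ and the constants. None of the constants depends on $\ell_0$.

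\emph{The strategy.} For each $t$ and each integer $\ell$ with $\ell_0\leq\ell\leq L_t$, Alice runs two campaigns. They are for the functions
\[
g_t\psi\qquad\text{and}\qquad b_{t,\ell}\,g_t\psi,\qquad\text{where }b_{t,\ell}=b(X_t,e^\ell),
\]
and both have level $\delta_\ell=e^{-\ell/(2a_2)}$. Their first stage $i$ and last stage $i'$ are as follows.
\begin{itemize}
\item If $Q\ell>L_t$, then $i=0$.
\item If $Q\ell\leq L_t$, then $i$ is the first stage with $\rho_i\leq e^{Q^2\ell}/R_t$.
\item In either case, $i'$ is the first stage with $\rho_{i'}\leq e^{-2A\ell}/R_t$.
\end{itemize}
In the second case $e^{Q^2\ell}/R_t\leq R_t^{-1/2}\leq e^{-\ell_0}<\rho_0$, and so
\begin{equation}\label{start}
\rho_iR_t\geq\beta^2e^{Q^2\ell}.
\end{equation}
Similarly $\rho_{i'}R_t\geq\beta^2e^{-2A\ell}$.

\emph{The strategy is legal.} If $Q\ell>L_t$, then $\rho_0R_t\leq R_t<e^{2Q^2\ell/\sigma}$. So in both cases $\rho_iR_t\leq e^{C\ell}$, and therefore $i'-i+1\leq C\ell$. All guards of the two campaigns have stopped once $\rho_j<\delta_\ell^{a_1}\rho_{i'}$. Consequently the pair $(t,\ell)$ causes a deletion at stage $j$ only if
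\[
|\log(\rho_jR_t)|\leq C\ell.
\]
For given $j$ and $\ell$, lacunarity leaves at most $C\ell$ such values of $t$. Each of them contributes at most $C\ell$ slabs, of width $\delta_\ell\rho_j$. The sum of the $\gamma$th powers of the widths at stage $j$ is thus at most
\[
\rho_j^\gamma\sum_{\ell\geq\ell_0}C\ell^2e^{-\gamma\ell/(2a_2)},
\]
which is less than $(\beta\rho_j)^\gamma$ when $\ell_0$ is large.

\emph{The strategy wins.} Fix $t$ and put $g=g_t\psi(x_\infty)$. We prove by downward induction on $\ell\in[\ell_0,L_t]$ that
\begin{equation}\label{goal}
\mu(g)\geq e^{-\ell}\qquad\text{and}\qquad\mu(b_{t,\ell}\,g)\geq e^{-\ell}.
\end{equation}
The main step is the power law
\begin{equation}\label{power}
\|g_t\psi v\|_i\geq ce^{Q\ell}\qquad(v\in\Omega),
\end{equation}
where $i$ is the first stage of the campaigns for $(t,\ell)$. If $Q\ell>L_t$, it follows from \eqref{expand}, since $i=0$ and $R_t^\sigma=e^{2QL_t}\geq e^{Q\ell}$.

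If $Q\ell\leq L_t$, then by induction \eqref{goal} holds with $Q\ell$ in place of $\ell$. Lemma \ref{fixed} with $T=e^{Q\ell}$ shows that
\[
|gv|\geq e^{Q\ell}\qquad\text{or}\qquad|X_tgv|\geq e^{-AQ\ell}.
\]
The first alternative gives \eqref{power}, because $x_\infty\in B_i$. Suppose that the second holds. By (U2), the derivative of $x\mapsto g_t\psi(x)v$ at $x_\infty$ along some vector of length at most $C$ equals $R_tX_tgv$. Applying Lemma \ref{analytic}(i) to the coordinates of this map and using \eqref{start}, we obtain
\[
\|g_t\psi v\|_i\geq c\rho_iR_t|X_tgv|\geq ce^{Q^2\ell-AQ\ell}=ce^{Q\ell}.
\]
This proves \eqref{power}.

Now let $b$ be either the identity or $b_{t,\ell}$, and let $f=bg_t\psi$. Since $\|b^{-1}\|\leq e^{A\ell}$, inequality \eqref{power} gives $\|fv\|_i\geq ce^\ell\geq1$ for all $v\in\Omega$. Lemma \ref{campaign} then gives $\|fv\|_{i'}\geq e^{-\ell/2}$. For $x\in B_{i'}$, (U1) provides $z\in\fu$ with $|z|\leq C\rho_{i'}$ and
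\[
f(x)f(x_\infty)^{-1}=\exp\big(b\,\ad(g_tz)\,b^{-1}\big).
\]
The exponent has norm at most $Ce^{2A\ell}R_t\rho_{i'}\leq C$. Hence
\[
|f(x_\infty)v|\geq c\|fv\|_{i'}\geq ce^{-\ell/2}\geq e^{-\ell},
\]
which is \eqref{goal}.

Taking $\ell=\ell_0$, we find that $\mu(g_t\psi(x_\infty))\geq e^{-\ell_0}$ whenever $L_t\geq\ell_0$. By lacunarity this excludes only finitely many $t$. So $x_\infty\in S$, and the proposition follows from Theorem \ref{props}(5). \qed

\subsection{Proof of Theorem \ref{lacunary}}\label{pflac}

There is nothing to prove if $\Gamma$ is uniform. Otherwise we are in case (B) if $G$ has real rank one. If the rank is larger, we are in case (A) by Margulis's arithmeticity theorem for non-uniform irreducible lattices \cite[Theorem 5.2.1 and Corollary 5.3.2]{Mor}. Take $\fu=\fg$. For small $U$, the maps $x\mapsto e^xg_*\Gamma$ with $g_*\in G$ form an atlas. So by Proposition \ref{main} it suffices to verify \eqref{expand}.

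Fix a ball $B\subseteq U$, an element $g\in G$ of norm $R$ on $\fg$, and a vector $v\in g_*\Omega$. Put $M=\sup_{x\in B}|ge^xv|$. By analyticity, the operators $e^x$ with $x\in B$ span the same subspace $\mathcal A\subseteq\operatorname{End}(V)$ as the whole of $G$. Choosing a basis of $\mathcal A$ among them, we see that $|gav|\leq C\|a\|M$ for all $a\in\mathcal A$.

Decompose $V=\bigoplus V_l$ into irreducible representations, and write $v=\sum v_l$. If $v_l\neq0$, then $\mathcal Av_l=V_l$. By compactness, each unit vector of $V_l$ equals $av_l$ for some $a\in\mathcal A$ with $\|a\|\leq C/|v_l|$. Therefore
\[
M\geq c\,\|g|_{V_l}\|\,|v_l|\qquad\text{for every }l.
\]
Since $g|_{V_l}$ has determinant one, its norm is at least one, and so $M\geq c|v|$.

Choose a simple ideal $\fg_1$ with $\|g|_{\fg_1}\|\geq cR$. If $\fg_1$ acts nontrivially on $V_l$, then it embeds equivariantly in $\operatorname{End}(V_l)$, whence
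\[
cR\leq\|g|_{V_l}\|\,\|g^{-1}|_{V_l}\|\leq\|g|_{V_l}\|^{\dim V_l}.
\]
Let $v'$ be the sum of the components $v_l$ for these $l$. We conclude that $M\geq cR^s|v'|$, where $s=1/\dim V$.

It remains to show that $|v'|\geq c|v|^{-p}$ for some fixed $p\geq0$. For then $M^{p+1}\geq cR^s$, which is \eqref{expand}. In case (B), $v_\fn$ has nonzero weight, so $v'=v$ and $|v|\geq\mu(g_*)$.

In case (A) we may assume that $g_*=1$, since $g_*$ preserves each $V_l$. Then $v$ is an integer vector. The ideal $\fg_1\otimes\C$ has a basis $Y_1,\dots,Y_k$ with algebraic coordinates with respect to $\Lambda$. The Galois conjugates of these vectors span a nonzero ideal defined over $\Q$, which must be $\fg\otimes\C$. Since $v$ is rational and is not annihilated by $\fg$, some $Y_iv$ is nonzero. Its coordinates are fixed linear forms in $v$ with algebraic coefficients, so Liouville's inequality gives $|Y_iv|\geq c|v|^{-p}$. Finally $|Y_iv|=|Y_iv'|\leq C|v'|$. \qed

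\subsection{Proof of Theorem \ref{flows}}

Each component of $G/\Gamma$ is a quotient of the identity component of $G$ by a lattice, so we may assume that $G$ is connected. We use the following standard structure theorem. There are finitely many surjective homomorphisms $\pi_i\colon G\to G_i$ onto connected semisimple groups with trivial centre and no compact factors, and irreducible lattices $\Gamma_i\supseteq\pi_i(\Gamma)$ in $G_i$, such that the map
\[
G/\Gamma\longrightarrow\prod_iG_i/\Gamma_i
\]
is proper. To obtain it, first divide by the product of the radical and the compact factors of a Levi subgroup, in which $\Gamma$ induces a uniform lattice (see \cite{Geng}). Then divide by the centre and split the lattice into irreducible ones \cite[Corollary 5.17 and Theorem 5.22]{Rag}.

Write $F=\{g_t\sep t\in\R\}$. An $F$-orbit is bounded if and only if its image in every $G_i/\Gamma_i$ is bounded. Each $\Ad\pi_i(g_t)$ is diagonalisable. If all the eigenvalues have modulus one, then $\pi_i(F)$ is relatively compact and the $i$th factor imposes no condition. Otherwise, as the determinant is one, $\|\Ad\pi_i(g_t)\|$ is comparable to a growing exponential in each of the directions $t\to\pm\infty$. These norms are then lacunary for $t\in\Z$, and boundedness at integer times implies boundedness at all times. By Theorem \ref{lacunary}, the points of $G_i/\Gamma_i$ with bounded orbit form a HAW set.

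In exponential charts, the map $G/\Gamma\to G_i/\Gamma_i$ is the linear surjection $d\pi_i$. So the preimage of this set is HAW by Theorem \ref{props}(3) and (4). Intersecting over $i$ completes the proof. \qed

\subsection{Proof of Theorem \ref{matrices}}

Let $d=m+n$, and put
\[
h=\operatorname{diag}(w_1,\dots,w_m,-s_1,\dots,-s_n),\qquad u_\Theta=\begin{pmatrix}I_m&\Theta\\0&I_n\end{pmatrix}.
\]
By the Dani correspondence \cite[Theorem 2.5]{K98}, $\Theta\in\Bad$ if and only if $\{e^{th}u_\Theta\Z^d\sep t\geq0\}$ is bounded in $\SL_d(\R)/\SL_d(\Z)$. Passing to the adjoint group, we are in case (A) with $\Lambda=\mathfrak{sl}_d(\Z)$. Let $\fu$ be the abelian subalgebra formed by the upper right block. Let $g_t=e^{th}$ for integers $t\geq0$, and let $g_*=u_{\Theta_0}$ for an arbitrary $\Theta_0$. With a suitable multiple of the standard inner product, $R_t=e^{\lambda t}$, where $\lambda=\max w_i+\max s_j$. It again suffices to verify \eqref{expand}. This is a known kind of expansion estimate (compare \cite{Shi}), and we include the short proof.

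Write $V=V_0\oplus V_1$, where $V_0$ is the space of invariant vectors and $V_1=\fg V$. The decomposition is rational and $\Omega\cap V_0=\emptyset$. So the $V_1$-components of the vectors in $\Omega$ have length at least $c$. Let $\pi_+$ be the projection onto the sum of the eigenspaces of $h$ with positive eigenvalue. It vanishes on $V_0$. We claim that, for every ball $B$ of matrices,
\[
v\longmapsto\sup_{\Theta\in B}|\pi_+u_\Theta v|
\]
is a norm on $V_1$. Since $g_t$ expands the range of $\pi_+$ exponentially, the claim gives \eqref{expand}.

Suppose that this seminorm vanishes at some nonzero $v\in V_1$. As $u_\Theta v$ is a polynomial in $\Theta$, the span of all the vectors $u_\Theta v$ lies in $V_1\cap\ker\pi_+$. This span is invariant under $\fu$, so by Engel's theorem it contains a nonzero vector annihilated by $\fu$. Let $y\in V_1$ be a nonzero weight component of that vector for the diagonal subalgebra, with weight $\chi$. Then $\fu y=0$ and $\chi(h)\leq0$.

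Let $E_{ij}$ denote the matrix units, and put $h_{ij}=E_{ii}-E_{m+j,m+j}$ for $i\leq m$ and $j\leq n$. Since $E_{i,m+j}y=0$, the representation theory of $\mathfrak{sl}_2$ gives $\chi(h_{ij})\geq0$, with equality only if $E_{m+j,i}y=0$. But $h=\sum_{i,j}w_is_jh_{ij}$, so equality holds for all $i$ and $j$. Thus $y$ is annihilated by both off-diagonal blocks, and these generate $\mathfrak{sl}_d$. Hence $y\in V_0$, a contradiction.

By Proposition \ref{main}, $\Bad$ is HAW near every $\Theta_0$. The theorem now follows from Theorem \ref{props}. \qed

\subsection{Proof of Theorem \ref{compact}}

By Theorems \ref{props} and \ref{matrices}, $S$ is $\frac14$-winning. Let $\alpha=\frac18$ and $\beta\in(0,1)$. As in \cite{FFNS}, Alice plays the $(\alpha,\beta)$-game on $\KK(\R^{mn})$ by running many local games at once. Here each local game is a $(2\alpha,\beta/2)$-game on $\R^{mn}$, in which she follows a winning strategy for $S$.

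Suppose that Bob's ball has centre $E_j$ and radius $r_j$. Alice takes a finite $r_j/2$-dense subset of $E_j$. For each point $z$ of it, she treats $B(z,r_j/2)$ as a move by Bob in a local game. If $j=0$, this move starts a new game. If $j\geq1$, then $z$ is within $\alpha r_{j-1}-r_j$ of the centre of one of her previous local answers, which have radius $\alpha r_{j-1}$. The move is then a legal continuation of that game.

Her local answer is a ball $B(y,\alpha r_j)$ with $|y-z|\leq(1-2\alpha)r_j/2$. The set $F_j$ of these centres $y$ satisfies $d_H(F_j,E_j)\leq(1-\alpha)r_j$, and she plays $F_j$.

The local games form a finitely branching forest of nested balls. Every point of the outcome $E$ lies in one of Alice's local balls at each level. By K\"onig's lemma it is the outcome of a local game, so it belongs to $S$. Hence $\{E\sep E\subseteq S\}$ is winning. By \cite[Corollary 2.7]{FFNS}, the set $\{E\sep\dim_LE<mn-\varepsilon\}$ is not winning. It therefore cannot contain $\{E\sep E\subseteq S\}$, which proves the last assertion. \qed

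\end{document}
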